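\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assum}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\FF}{\mathbb F}
\newcommand{\OO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}
\newcommand{\cS}{\mathcal S}\newcommand{\bA}{\overline{\mathcal A}}
\newcommand{\fm}{\mathfrak m}\newcommand{\fd}{\mathfrak d}\newcommand{\fn}{\mathfrak n}
\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\DeclareMathOperator{\As}{As}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Gal}{Gal}
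\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Bloch--Kato for Asai $L$-functions]{On the Bloch--Kato conjecture for Asai $L$-functions of Bianchi modular forms at non-ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Bloch--Kato conjecture, Iwasawa theory, Bianchi modular forms, Asai $L$-functions}

\begin{abstract}
Let $\Psi$ be a cuspidal Bianchi newform of weight $(k,k)$, and let $p\ge\max(7,k+3)$ be a good prime at which $\Psi$ has large residual image. We make no assumption on the slope of $\Psi$ at $p$. We prove that the Bloch--Kato Selmer groups attached to the critical values of all Dirichlet twists of the Asai $L$-function of $\Psi$ vanish, away from the two near-central points. We also obtain the predicted dimension at the negative integers of the same parity. For $k\geq1$ we deduce the weak Leopoldt conjecture for the Asai representation, and we show that the Selmer module in the non-ordinary Iwasawa main conjecture is torsion. The proof uses neither an Euler system nor a motive. We show that a non-zero Selmer class would make a reducible, impure Galois representation automorphic on a definite unitary group.
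\end{abstract}
\maketitle

\section{Introduction}
The conjecture of Bloch and Kato \cite{BK} predicts that the order of vanishing of an $L$-function at an integer is the dimension of a Selmer group. One reason for constructing $p$-adic $L$-functions is that, through the Iwasawa main conjecture, they should control these Selmer groups along the cyclotomic tower.

For the Asai $L$-function of a Bianchi modular form, the $p$-adic $L$-function was constructed by Loeffler--Williams \cite{LW} at ordinary primes, and by Deo \cite{Deo} at non-ordinary primes of small slope. Deo asks for a main conjecture relating his distribution to a Selmer complex. Such a conjecture presupposes that the cohomology of this complex is torsion. It also implies that Selmer groups vanish where critical values do not. In this article we prove statements of both kinds.

Over a real quadratic field, such questions are approached with the Asai--Flach Euler system \cite{LLZ}. This is not possible here: a Bianchi manifold is not an algebraic variety, and the Asai--Eisenstein elements of \cite{LW} lie in Betti cohomology. The closest earlier work is that of Berger \cite{Ber} and Dummigan \cite{Dum}. They start from a conjectural congruence with a cusp form on $\mathrm{GSp}_4$ or $\mathrm U(2,2)$ and produce torsion classes in the Asai Selmer group. Our argument goes in the opposite direction, from a Selmer class to a cusp form. Patching was used to prove the vanishing of adjoint Selmer groups in \cite{NT,AHTW}. Those representations have weight zero, whereas ours have positive weight, and so we must work at a reducible point.

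\subsection{The main result}
Let $F$ be an imaginary CM field, $F^+$ its maximal totally real subfield, $\eta$ the quadratic character of $F/F^+$, and $c\in G_{F^+}$ a complex conjugation. We write $\varepsilon$ for the $p$-adic cyclotomic character, of Hodge--Tate weight $-1$, and $\omega$ for its reduction. For $\rho:G_F\to\GL_n$, put $\rho^c(g)=\rho(cgc)$. The \emph{Asai representation} $\As(\rho)$ of $G_{F^+}$ is the space of $n\times n$ matrices with
\[g\cdot X=\rho(g)X\rho^c(g)^{t}\quad(g\in G_F),\qquad c\cdot X=X^t .\]
For $n=2$ we use the following large image hypothesis.
\begin{itemize}
\item[(BI)] The image of $\bar\rho\times\bar\rho^c$ contains a conjugate of $\SL_2(\FF_p)\times\SL_2(\FF_p)$.
\end{itemize}

Suppose that $F$ is imaginary quadratic, and let $\Psi$ be a cuspidal Bianchi newform of weight $(k,k)$ and level $\mathfrak N$, with $k\ge0$ as in \cite{Deo}. Let $\rho_\Psi$ be its $p$-adic Galois representation, normalized by geometric Frobenius, and put $V=\As(\rho_\Psi)$. For a Dirichlet character $\theta$, let $L(V\otimes\theta,s)$ be the primitive Asai $L$-function. Its critical points to the left of the centre are the $s=j+1$ with $0\le j\le k$ and $(-1)^j\theta(-1)=1$.

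\begin{thmx}[Theorem \ref{bk}]\label{thmA}
Let $p\geq\max(7,k+3)$ be unramified in $F$ and prime to $\mathfrak N$, and assume that $\rho_\Psi$ satisfies \textup{(BI)}. Let $\theta$ be any Dirichlet character, and let $j<k$ be an integer with $j\ne-1$ and $(-1)^j\theta(-1)=1$. Put $W=(V\otimes\theta)(j+1)$. Then $H^1_f(\QQ,W)=0$, and
\[\dim H^1_f(\QQ,W^\vee(1))=\operatorname{ord}_{s=j+1}L(V\otimes\theta,s)=
\begin{cases}0&\text{if }0\le j<k,\\ 1&\text{if }j\le-2.\end{cases}\]
\end{thmx}

This follows from a theorem over any CM field, in which $\rho$ need not be automorphic. We write $\mathrm{Ver}$ for the transfer from $F^+$ to $F$. Potential diagonalizability is recalled in Section \ref{local}.

\begin{thmx}[Theorem \ref{main}]\label{thmB}
Let $p\ge7$. Let $\rho:G_F\to\GL_2(\overline\QQ_p)$ be unramified almost everywhere, and potentially diagonalizable with distinct Hodge--Tate weights above $p$. Let $\chi$ be a totally odd de Rham character of $G_{F^+}$, and put $W=\As(\rho)\otimes\chi$. Write $\nu=(\det\rho\circ\mathrm{Ver})\chi^2$ as $\varepsilon^{-w}$ times a character of finite order. Assume that
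\begin{enumerate}
\item $\rho$ satisfies \textup{(BI)};
\item $\bar\eta$ is not a product of powers of $\omega$ and $\bar\nu$;
\item $w>0$, and $0$ is not a Hodge--Tate weight of $W$.
\end{enumerate}
Then $H^1_f(F^+,W)=0$.
\end{thmx}

If $W$ is pure, then $w$ is its weight. Hypothesis (BI) excludes CM forms and twists of base changes. For a non-CM elliptic curve which is not geometrically isogenous to its conjugate, it holds for almost all $p$. This gives cases of Jannsen's conjecture (Corollary \ref{ell}).

\subsection{Outline of the proof}
After twisting $\rho$, the representation $W$ and its dual are the two off-diagonal blocks in the adjoint of $r_0=\rho\oplus\rho^{c\vee}$. The group $H^1_f(W^\vee)$ is non-zero by an Euler characteristic count. We prove in Theorem \ref{purity}, for blocks of any size, that if $H^1_f(W)$ is also non-zero and $r_0$ is congruent to a suitable cusp form, then $r_0$ is itself attached to a cusp form. This is impossible, because $r_0$ is not pure. The cusp form congruent to $r_0$ is found only after tensoring with an auxiliary representation, by Harris' trick \cite{Har,BLGGT}.

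The difficulty is that Taylor--Wiles primes do not kill the off-diagonal obstructions of a split residual representation. We therefore deform with values in orders
\[\cA=\begin{pmatrix}M_n(D)&M_n(\fb)\\ M_n(\fc)&M_n(D)\end{pmatrix},\qquad \fb,\fc\subset\fm_D .\]
The reduction $\cA/\fm_D\cA$ remembers the extension classes in both directions. If the Galois group spans this reduction, then all global obstructions disappear after patching (Proposition \ref{lift}). We can then join $r_0$ to an automorphic point by a chain of explicit irreducible families. The family through $r_0$ has base $\OO[[u,s,t]]/(st-p^{e+1}u)$. Here $u$ deforms the local representations, and $s$ deforms the global one.

Several ingredients come from earlier work. The orders $\cA$ are generalized matrix algebras in the sense of Bella\"iche--Chenevier \cite{BC}. Passing through points of characteristic $p$ is the method of Skinner--Wiles \cite{SW} and Thorne \cite{Th1}. Patched Galois groups are used by Dotto--Thorne \cite{DT}. They also record Pan's remark that one should work over the closed point of the local lifting rings. Our use of base change, which makes local data $p$-adically small and keeps the global image, is close in spirit to \cite{Th2}.

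\subsection{Selmer groups in the cyclotomic tower}
Fix $\theta$. Call a component of the space of characters $\kappa$ of $\Gal(\QQ(\mu_{p^\infty})/\QQ)$ \emph{odd} or \emph{even} according to the parity of $\theta\kappa$. The critical values interpolated in \cite{LW,Deo} lie on the odd components.

\begin{thmx}[Theorem \ref{iw}]\label{thmC}
Let $\Psi$ and $p$ be as in Theorem \ref{thmA}, and let $\theta$ be any Dirichlet character.
\begin{enumerate}
\item The cyclotomic Iwasawa cohomology $H^2_{\mathrm{Iw}}(V\otimes\theta)$ is torsion on the even components. If $k\ge1$, it is torsion on all components.
\item Let $k\ge1$, and choose a Frobenius eigenline in $\mathbb D_{\mathrm{crys}}(V)$ of slope less than $k+1$. The associated Selmer complex over the distribution algebra has torsion cohomology on every odd component.
\end{enumerate}
\end{thmx}

\begin{rem}
We do not prove the equality of ideals in the main conjecture. Our method needs $r_0$ to have distinct Hodge--Tate weights, which excludes $j=k$ and $j=-1$. In particular, it says nothing about the critical value when $k=0$. It also does not treat the opposite parity of $j$.
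\end{rem}

\subsection{Plan of the article}
Section \ref{prelim} collects the facts that we quote. Section \ref{orders} develops deformation theory with values in orders. In Section \ref{patching} we prove the purity theorem, and in Section \ref{vanishing} we deduce Theorem \ref{thmB}. The last section contains the proofs of Theorems \ref{thmA} and \ref{thmC}.

\section{Polarized Galois representations}\label{prelim}
\subsection{Setup and notations}\label{setup}
Let $p$ be odd. Let $E/\QQ_p$ be a finite extension with ring of integers $\OO$, uniformizer $\varpi$ and residue field $\FF$. We enlarge $E$ when convenient. Let $K$ be an imaginary CM field with quadratic character $\eta$, and let $d=[K^+:\QQ]$.

Put $N=2n$ and $\Omega=\left(\begin{smallmatrix}0&1_n\\1_n&0\end{smallmatrix}\right)$. Let an involution $\jmath$ act on $\GL_N$ by $g\mapsto\Omega g^{-t}\Omega$. A representation $r$ of $G_K$ is \emph{polarized} if there is a perfect symmetric pairing with $\langle r(g)x,r^c(g)y\rangle=\langle x,y\rangle$. In a basis with Gram matrix $\Omega$, this says that $r$ extends to $G_{K^+}\to\GL_N\rtimes\langle\jmath\rangle$ with $c\mapsto\jmath$.

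For $\Sigma:G_K\to\GL_n$, the representation $\Sigma^\sharp=\diag(\Sigma,(\Sigma^c)^{-t})$ is polarized. As $G_{K^+}$-modules,
\[\ad\Sigma^\sharp=\fd\oplus W(\Sigma)\oplus W(\Sigma)^\vee,\qquad W(\Sigma)=\As(\Sigma)\otimes\eta .\]
Here $\fd=M_n\times M_n$ is the block diagonal part, and $W(\Sigma)$ is the upper right block. The fixed space of any complex conjugation has dimension $n^2$ on $\fd$, and $n(n-1)/2$ on each of the other two summands.

An \emph{admissible extension} replaces $K$ by $KL$, where $L/K^+$ is totally real, solvable, and linearly disjoint from a finite extension fixed in advance. The completions of $L$ at finitely many finite places can be prescribed to be any Galois extensions \cite[Lemma 4.1.2]{CHT}. Restriction to a finite extension is injective on $H^1_f$ of an $E$-representation.

Suppose that the places above $p$ split in $K$. Let $\chi$ be a de Rham character of $G_{K^+}$ of constant sign and of Hodge--Tate weight $h$. Given integers with $h_\tau+h_{\tau c}=h$, there is a de Rham character $\psi$ of $G_K$ with weights $h_\tau$ and $\psi\psi^c=\chi|_{G_K}$ \cite[Lemma A.2.5]{BLGGT}.

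Finally, let $W$ be an irreducible de Rham representation of $G_{K^+}$ of dimension greater than one. Global duality \cite[II.2.2]{FPR} gives
\begin{equation}\label{euler}
\dim H^1_f(W)-\dim H^1_f(W^\vee(1))=\sum_\tau\#\{h\in\mathrm{HT}_\tau(W):h<0\}-\sum_{v\mid\infty}\dim W^{c_v}.
\end{equation}

\subsection{Local lifting rings}\label{local}
Let $v$ be a finite place of $K$, and consider the universal lifting ring of the trivial representation $G_{K_v}\to\GL_N(\FF)$. For $v\nmid p$, a \emph{component} is an irreducible component of its spectrum with generic point of characteristic zero. For $v\mid p$, we fix distinct Hodge--Tate weights, and a \emph{component} is an irreducible component of Kisin's reduced, $\OO$-flat crystalline quotient. We take $E$ so large that all components are geometrically irreducible. The following facts are in \cite{Kis} and \cite[\S\S1.2--1.4]{BLGGT}.
\begin{itemize}
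\item A component has dimension $1+N^2$ if $v\nmid p$, and $1+N^2+[K_v:\QQ_p]N(N-1)/2$ if $v\mid p$. It is stable under conjugation by $\GL_N$ of the coefficient ring.
\item For $v\mid p$ the generic fibre is regular. Its tangent space at $r$ consists of the cocycles with class in $H^1_f(K_v,\ad r)$.
\item For $v\nmid p$, call $r$ \emph{generic} if $H^0(K_v,\ad r(1))=0$. A generic lift is a regular point. Two generic lifts on one component have isomorphic restrictions to inertia.
\end{itemize}
We write $r\sim r'$ if $r$ and $r'$ lie on a common component. For $v\mid p$ this is an equivalence relation, compatible with sums, tensor products, restriction and unramified twists with trivial reduction. A representation is \emph{potentially diagonalizable} if, over some finite extension, it is $\sim$ a sum of crystalline characters. This holds if $K_v/\QQ_p$ is unramified and $r$ is crystalline with weights in $[0,p-2]$.

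\begin{lem}\label{homog}
The ideal of a component is homogeneous for the action of the diagonal torus. Two lifts over $\overline\ZZ_p$ which are conjugate over $\overline\QQ_p$ lie on the same components.
\end{lem}
\begin{proof}
Let $f=\sum f_\lambda$ be the weight decomposition of an element of the ideal, and let $y$ be a $\overline\ZZ_p$-point of the component. The convergent Laurent series $\sum f_\lambda(y)t^\lambda=f(tyt^{-1})$ vanishes for all diagonal $t\in\GL_N(\overline\ZZ_p)$. Hence every $f_\lambda(y)$ is zero. This proves the first assertion, and the second follows from the Cartan decomposition.
\end{proof}

\subsection{Automorphic representations}
Fix a de Rham character $\xi$ of $G_K$ with $\xi\xi^c=\varepsilon^{1-N}$. We call $r$ \emph{automorphic} if $r\otimes\xi$ is attached to a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_N(\mathbb A_K)$. Such an $r$ is polarized, pure of weight zero, and generic at all $v\nmid p$. It satisfies local--global compatibility \cite[Theorem 2.1.1, Lemma 1.3.2]{BLGGT}. Solvable base change and cyclic induction preserve automorphy, provided that the result is irreducible and has distinct Hodge--Tate weights \cite{AC}, \cite[Lemma 2.2.2 and \S4.1]{BLGGT}.

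\begin{lem}\label{det}
If $\Sigma^\sharp$ is de Rham and pure of weight zero, then $\det\Sigma\cdot\det\Sigma^c$ has finite order.
\end{lem}
\begin{proof}
This character extends to the de Rham character $\det\Sigma\circ\mathrm{Ver}$ of $G_{K^+}$. So it is a power of $\varepsilon$ times a character of finite order, and it has weight zero.
\end{proof}

\section{Deformations with values in orders}\label{orders}
Let $\bar r=\bar\Sigma^\sharp$ with $\bar\Sigma:G_K\to\GL_n(\FF)$, and assume that $\FF$ contains all eigenvalues of the elements of $\bar r(G_K)$. Put $z=\diag(1_n,-1_n)$ and $H=\bar r(G_{K(\zeta_p)})$. An element of $\fd$ is \emph{regular} if it has $N$ distinct eigenvalues.

\begin{assum}\label{ass}\hfill
\begin{enumerate}
\item[(A1)] The group $H$ contains $z$ and has no quotient of order $p$. Its regular elements span $\fd$, and $H^1(H,\fd)=0$.
\item[(A2)] The $G_K$-modules $\ad\bar r$ and $\ad\bar r(1)$ have no common Jordan--H\"older factor. Some element of $G_K$ has no non-zero fixed vector in $\ad\bar r(1)$.
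\item[(A3)] The group $\bar r(G_{K^+})$ has a subgroup $\Theta$ of order prime to $p$, containing $z$ and $\jmath$, such that $\Theta_0=\Theta\cap\GL_N$ spans $\fd$.
\end{enumerate}
\end{assum}
These conditions are preserved by admissible extensions. By (A1), the two blocks of $\bar r$ are absolutely irreducible and non-isomorphic on $G_{K(\zeta_p)}$. By (A2), $\zeta_p\notin K$.

\subsection{Rigid lifts}
Let $S$ be a finite set of finite places of $K^+$ which split in $K$. We assume that it contains the places above $p$ and those where $\bar r$ ramifies. For $v\in S$ fix a decomposition group $G_v\subset G_K$, and assume that $\bar r|_{G_v}$ is trivial.

For a further finite set of places $Q$, let $\Gamma_Q$ be the largest quotient of $G_{K^+,S\cup Q}$ in which $\ker\bar r$ is pro-$p$. Put $\Gamma=\Gamma_\emptyset$. These groups are finitely generated. By the Schur--Zassenhaus theorem, we can lift $\Theta$ to a subgroup of $\Gamma$ containing $c$, and then likewise to each $\Gamma_Q$. Fix a lift $r_\Theta:\Theta\to\fd(\OO)^\times\rtimes\langle\jmath\rangle$ of the inclusion, sending $c$ to $\jmath$. A lift of $\bar r$ is \emph{rigid} if its restriction to $\Theta$ is $r_\Theta$. We denote the blocks of a lift $r$ by $r_{11},r_{12},r_{21},r_{22}$.

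\begin{lem}\label{rigid}\hfill
\begin{enumerate}
\item For a rigid lift, the $\OO$-algebra generated by traces contains the entries of $r_{11}(g)$ and $r_{22}(g)$. It also contains the product of any entry of $r_{12}(g)$ with any entry of $r_{21}(h)$.
\item Let $r$ be a polarized representation over $\overline\QQ_p$, unramified outside $S\cup Q$, with semisimplified reduction $\bar r$. Then $r$ is conjugate to a rigid lift on $\Gamma_Q$. If $r$ is irreducible, we may arrange that the entries of $r_{12}$ and those of $r_{21}$ generate the same non-zero ideal.
\end{enumerate}
\end{lem}
\begin{proof}
The map $\OO[\Theta_0]\to\fd(\OO)$ is onto. Hence the diagonal entries have the form $\tr r(xg)$ with $x\in\OO[\Theta_0]$. Apply this to $r_{11}(gxh)$, where $x$ maps to an elementary matrix in the second block, to obtain the products.

For (2), note that $r(\ker\bar r)$ is pro-$p$. Since $p\nmid|\Theta|$, we may conjugate $r$ so that it agrees with $r_\Theta$ on $\Theta_0$. The Gram matrix of the pairing is then $\Omega\diag(\lambda,\lambda')$, and $\lambda=\lambda'$ by symmetry. By the formulas in (1), the diagonal blocks are integral and lift those of $\bar r$, and the products of off-diagonal entries have positive valuation. Conjugating by a suitable $\diag(t,t^{-1})$ finishes the proof.
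\end{proof}

\subsection{Full homomorphisms}
Let $D$ be a complete Noetherian local $\OO$-algebra with residue field $\FF$ and maximal ideal $\fm$. Let $\fb,\fc\subset\fm$ be ideals, and let $\cA\subset M_N(D)$ be the order displayed in the introduction. Then
\[\bA=\cA/\fm\cA=\fd\oplus\fn,\qquad \fn=\bigl(W(\bar\Sigma)\otimes\fb/\fm\fb\bigr)\oplus\bigl(W(\bar\Sigma)^\vee\otimes\fc/\fm\fc\bigr),\qquad\fn^2=0 .\]
The notion of a rigid lift makes sense with values in $(\cA/I\cA)^\times\rtimes\langle\jmath\rangle$, for any ideal $I\subset\fm$. A rigid lift $r:\Gamma\to\bA^\times\rtimes\langle\jmath\rangle$ is \emph{full} if $r(G_K)$ spans $\bA$. It makes $\bA$ a $\Gamma$-module by conjugation.

The span of $r(G_K)$ is a $\fd$-bimodule. So $r$ is full exactly when it identifies $(\fb/\fm\fb)^\vee$ and $(\fc/\fm\fc)^\vee$ with subspaces of the finite spaces $Z^1(\Gamma,W(\bar\Sigma))$ and $Z^1(\Gamma,W(\bar\Sigma)^\vee)$. In particular, there are only finitely many full pairs $(\bA,r)$ up to isomorphism. We call an element of $\bA$ regular if its image in $\fd$ is regular.

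\begin{lem}\label{big}
Let $r$ be full and $m\ge1$, and let $L$ be the field cut out by $r$ over $K(\zeta_{p^m})$.
\begin{enumerate}
\item The regular elements of $r(G_{K(\zeta_{p^m})})$ span $\bA$.
\item $H^1(\Gal(L/K),\bA^\vee(1))=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $U$ be the additive group of $u\in\fn$ with $1+u\in r(G_K)$. If $h=h_0(1+u)$ lies in $r(G_K)$, with $h_0\in\fd$, then $zh^{-1}zh=1+2u$. Hence $r(G_K)=\bar r(G_K)\ltimes U$, and fullness says that $\fd U$ spans $\fn$. The image of $G_{K(\zeta_p)}$ is $H\ltimes U$. It has no quotient of order $p$, since $z$ acts on $U$ by $-1$. So it is also the image of $G_{K(\zeta_{p^m})}$. For regular $\phi\in H$, all the elements $\phi(1+u)$ are regular, and (1) follows from (A1).

For regular $\phi$, the map $u\mapsto u-\phi^{-1}u\phi$ is injective on $\fn$, hence bijective on $U$. Therefore
\begin{equation}\label{comm}
\text{the commutators $[x,u]$, with $x\in\fd$ and $u\in U$, span $\fn$.}
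\end{equation}

We have $\Gal(L/K)=G'\ltimes U$, where $G'=\Gal(K(\bar r,\zeta_{p^m})/K)$ is the centralizer of $z\in H$. The group $H^1(G',\fn^\vee(1))$ vanishes because $z$ acts by $-1$. The group $H^1(G',\fd^\vee(1))$ vanishes by inflation--restriction, since $H^1(H,\fd)=0$, $\fd^H=\FF^2$ and $\omega\neq1$ on $G_K$. So any class is represented by a cocycle $f$ which is zero on $G'$. Then $f|_U$ is $G'$-equivariant.

Let $f_1:U\to\fn^\vee(1)$ be the homomorphism induced by $f$. Since $U$ is abelian, the cocycle relation gives
\[f_1(u)([x,u'])=f_1(u')([x,u])\qquad(x\in\fd,\ u,u'\in U).\]
By \eqref{comm}, any $\FF$-linear relation in $\fn$ among elements of $U$ is also satisfied by their images under $f_1$. Thus $f_1$ extends to an $\FF[G_K]$-linear map $\FF U\to\fn^\vee(1)$, which is zero by (A2). So $f|_U$ is an equivariant homomorphism to $\fd^\vee(1)$. The element $z$ acts by $-1$ on the source and trivially on the target, and hence $f=0$.
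\end{proof}

\subsection{Taylor--Wiles primes}
By (A2), we can fix a place $v_a\notin S$, split in $K$, with $H^0(K_{v_a},\ad\bar r(1))=0$. Every lift of $\bar r$ is unramified at $v_a$.

\begin{prop}\label{tw}
There is an integer $q$ with the following property. For every $m$ there is a set $Q_m$ of $q$ places outside $S\cup\{v_a\}$ such that
\begin{enumerate}
\item each $v\in Q_m$ splits completely in $K(\zeta_{p^m})$, and $\bar r(\mathrm{Frob}_v)$ is regular;
\item for every full pair $(\bA,r)$, and every quotient $M$ of a finite sum of copies of $\bA$, the map
\[H^1(G_{K^+,S\cup Q_m},M^\vee(1))\to\bigoplus_{v\in Q_m}H^1(K^+_v,M^\vee(1))\]
is injective.
\end{enumerate}
\end{prop}
\begin{proof}
By (A2), the $G_K$-module $\bA^\vee(1)$ has no trivial constituent. So $H^1(M^\vee(1))$ embeds in a sum of copies of $H^1(\bA^\vee(1))$, and we may take $M=\bA$. A class in the kernel lies in the finite group $H^1(G_{K^+,S},\bA^\vee(1))$. As there are finitely many pairs, it suffices to detect each non-zero class $[f]$ of this group at a place satisfying (1).

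By Lemma \ref{big}(2), there is $h\in G_L$ with $f(h)\ne0$. By Lemma \ref{big}(1), there is $g\in G_{K(\zeta_{p^m})}$ with $r(g)$ regular and $f(h)(r(g))\neq0$. Evaluation at $r(g)$ kills $(g-1)\bA^\vee(1)$, and $f(hg)=f(h)+f(g)$. Hence $[f]$ is non-zero on the procyclic group generated by $g$, or on the one generated by $hg$. Now apply the Chebotarev density theorem.
\end{proof}

\subsection{The patched Galois group}
The group $\Gamma_{Q_m}$ is generated by lifts of generators of $\Gamma$, together with generators of inertia at the places of $Q_m$. Choose a free profinite group $\Phi$ of finite rank and surjections $\Phi\to\Gamma_{Q_m}$. We require that designated basis elements map to
\begin{itemize}
\item lifts of fixed generators of $\Gamma$, and the elements of $\Theta$;
\item fixed topological generators of $G_v$, for each $v\in S$;
\item a Frobenius element $\phi_i$ and a generator $\tau_i$ of inertia at the $i$-th place of $Q_m$.
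\end{itemize}
Pass to a subsequence along which the maps $\Phi\to\Gamma$ converge and, for every finite group $T$, the set of homomorphisms $\Phi\to T$ factoring through $\Gamma_{Q_m}$ is eventually constant. Let $\Pi$ be the quotient of $\Phi$ by the intersection of the kernels of the homomorphisms in these eventual sets. Then
\begin{equation}\label{limit}
\mathrm{Hom}(\Pi,T)=\mathrm{Hom}(\Gamma_{Q_m},T)\quad\text{for $m$ large in terms of $T$.}
\end{equation}
The group $\Pi$ surjects onto $\Gamma$, contains $\Theta$, and receives maps from the groups $G_v$. The elements $\phi_i$ and $\tau_i$ commute in $\Pi$.

\begin{prop}\label{lift}
Let $I\subset\fm$ be an ideal. Let $r:\Pi\to(\cA/I\cA)^\times\rtimes\langle\jmath\rangle$ be a rigid lift whose reduction modulo $\fm\cA$ factors through $\Gamma$ and is full. For each $v\in S$, let $r_v:G_v\to\cA^\times$ lift $r|_{G_v}$. Then $r$ has a rigid lift $\tilde r:\Pi\to\cA^\times\rtimes\langle\jmath\rangle$ such that each $\tilde r|_{G_v}$ is conjugate to $r_v$ under $1+I\cA$.
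\end{prop}
\begin{proof}
It suffices to lift modulo $\fm I\cA$, and then to repeat with $\fm I$ in place of $I$. The conjugating elements converge. The kernel $M=I\cA/\fm I\cA$ of this step is a quotient of $\bA\otimes I/\fm I$.

First we lift $r(\phi_i)$ and $r(\tau_i)$ to commuting elements. Lift $r(\phi_i)$ arbitrarily to $\cA$. As it is regular, Hensel's lemma gives spectral idempotents $e_1,\dots,e_N\in\cA$ of rank one, and $e_a\cA e_a=De_a$. Since $r(\tau_i)$ commutes with these idempotents modulo $I\cA$, it has a lift $\sum t_ae_a$ with $t_a\in1+\fm$.

The group extension with kernel $M$ is pulled back from an extension of finite groups. For large $m$, \eqref{limit} turns our problem into an embedding problem for $G_{K^+,S\cup Q_m}$. It is solvable at $v\in S$ by hypothesis. It is solvable at the places of $Q_m$, because $p^m$ kills the chosen lifts of the $\tau_i$ in the finite group. By Poitou--Tate duality and Proposition \ref{tw}, a locally trivial class in $H^2(G_{K^+,S\cup Q_m},M)$ is zero, and
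\[H^1(G_{K^+,S\cup Q_m},M)\to\bigoplus_{v\in S}H^1(G_v,M)\]
is onto. So there is a solution whose restrictions are conjugate to the $r_v$ under $1+M$. It factors through $\Gamma_{Q_m}$, and so defines a homomorphism on $\Pi$. As $H^1(\Theta,M)=0$, one of its conjugates under $1+M$ is rigid.
\end{proof}

For a $\Pi$-module $M$, let $Z(M)$ be the group of continuous cocycles which vanish on $\Theta$ and on $G_v$ for all $v\in S$.

\begin{lem}\label{count}
If $(\bA,r)$ is full and $r$ is trivial on every $G_v$, then $Z(\bA)$ has dimension
\[g=1+Nq-N^2|S|-dN(N-1)/2\]
whenever $\fb$ and $\fc$ are non-zero principal ideals.
\end{lem}
\begin{proof}
By \eqref{limit} we may compute with $G_{K^+,S\cup Q_m}$. Let $\mathrm{Sel}$ be the group of classes which are trivial at $S$. Its dual Selmer group is zero by Proposition \ref{tw}, and $H^0(\bA^\vee(1))=0$. At a place of $Q_m$ we have $h^1-h^0=h^2=N$. The Greenberg--Wiles formula gives
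\[\dim\mathrm{Sel}=h^0(\bA)+Nq-N^2|S|-dN(N-1)/2 .\]
Each class is represented by a cocycle vanishing on $\Theta$. If the class is in $\mathrm{Sel}$, this cocycle vanishes on each $G_v$, since $G_v$ acts trivially. The coboundaries vanishing on $\Theta$ form a space of dimension $\dim\bA^\Theta-h^0(\bA)$. Finally, $\bA^\Theta=\FF z$.
\end{proof}

\section{Patching and purity}\label{patching}
\begin{thm}\label{purity}
Let $\Sigma:G_K\to\GL_n(\OO)$ be unramified almost everywhere, and suppose that the reduction $\bar r$ of $r_0=\Sigma^\sharp$ satisfies Assumption \ref{ass}. Let $r_1$ be an irreducible automorphic representation with the same semisimplified reduction. Assume that
\begin{enumerate}
\item at each $v\mid p$, we have $r_0\sim r_1$ over a finite extension of $K_v$;
\item at each $v\nmid p$, the monodromy operators of $r_0$ and $r_1$ have the same Jordan type.
\end{enumerate}
If $H^1_f(K^+,W(\Sigma))$ and $H^1_f(K^+,W(\Sigma)^\vee)$, with coefficients in $E$, are both non-zero, then $r_0$ is pure of weight zero.
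\end{thm}
The proof takes up this section.

\subsection{Two base changes}
We first make an admissible extension which preserves the image of $r_1$. We may then assume that $K/K^+$ is unramified at all finite places, that $d$ is even, and that there is a set $S$ as in Section \ref{orders} outside which $r_0,r_1,\xi$ are unramified. We may also assume that these three representations are crystalline above $p$, that $r_0\sim r_1$ there, and that inertia acts unipotently at the other places of $S$.

Conjugate $r_0$ and $r_1$ to rigid lifts, keeping $r_0$ block diagonal. By Lemma \ref{rigid}, we may suppose that the entries of each off-diagonal block of $r_1$ generate the ideal $(s_1)$, where $0\ne s_1\in\varpi\OO$. Represent non-zero classes in the two Selmer groups by cocycles $\beta,\gamma$ of $\Gamma$ which vanish on $\Theta$. Scale them to be integral and non-zero modulo $\varpi$.

For each $v\in S$ there is an analytic family of representations of $G_v$ over a small disc,
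\[r_v(s)=\bigl(1+s(\beta+\gamma)+O(s^2)\bigr)r_0 .\]
For $v\mid p$ we take a curve with this tangent vector in the smooth crystalline lifting space. For $v\nmid p$ the class of $\beta+\gamma$ is unramified. We then take $r_v(s)=(1+sX)r'(s)(1+sX)^{-1}$ for a suitable matrix $X$. Here $r'(s)$ agrees with $r_0$ on inertia and sends Frobenius to $(1+sY)r_0(\mathrm{Frob})$, where $Y$ commutes with the image of inertia.

Choose $e$ so large that each $r_v(p^eu)$ has entries in $\OO[[u]]$ and is linear in $u$ modulo $p^{e+1}$, and that $p^eX$ and $p^eY$ are integral. Then $r_v(p^eu)$ has finite image modulo $p^{e+1}$.

Now make a second admissible extension, whose absolute Galois group still surjects onto $\Gamma$. This is a linear disjointness condition, since the Frattini subgroup of $\Gamma$ is open. The group $\Theta$ lifts, and $r_0,r_1,\beta,\gamma$ restrict to data of the same kind, with the same $s_1$. Each new place above $v$ has a decomposition group which is conjugate into $G_v$ by an element trivial in $\Gamma$. So the families $r_v$ restrict as well. By prescribing the local extensions, we arrange that
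\begin{equation}\label{small}
r_v(p^eu)\equiv1\pmod{p^{e+1}},\qquad r_1|_{G_v}\equiv1\pmod{s_1^2}\qquad(v\in S).
\end{equation}
For $v\nmid p$, hypothesis (2) gives a conjugate of $r_1|_{G_v}$ which agrees with $r_0$ on inertia. We also arrange that this conjugate is a lift of the trivial representation.

The point $r_1|_{G_v}$ is regular, so it lies on a unique component $\cC_v$. \emph{The family $r_v(p^eu)$ lies on $\cC_v$.} For $v\mid p$, this holds because $\cC_v$ is the only component through $r_0$. For $v\nmid p$, the lifts which agree with $r_0$ on inertia are parametrized by a power series ring over $\OO$. So they lie on one component, which is $\cC_v$ by Lemma \ref{homog}.

From now on $K$ and $E$ are fixed. We construct $Q_m$ and $\Pi$ for these fields.

\subsection{Patching arguments}
Let $R_Q$ be the universal ring for rigid lifts on $\Gamma_Q$ whose restrictions above $p$ factor through the crystalline lifting rings with the weights of $r_1$. Define $R$ in the same way for $\Pi$. Conjugation by $\diag(t,t^{-1})$ commutes with $r_\Theta$. By Lemma \ref{homog}, these rings are therefore topologically graded, with $r_{12}$ in degree $1$ and $r_{21}$ in degree $-1$. Their degree zero parts $R_{Q,0}$ and $R_0$ are complete Noetherian local rings. By Lemma \ref{rigid}, they are topologically generated by traces.

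Let $G$ be the definite unitary group in $N$ variables for $K/K^+$ which is quasi-split at all finite places. By \cite[Th\'eor\`eme 5.4]{Lab}, $r_1$ comes from an automorphic representation of $G$. Choose a level at which it has fixed vectors, hyperspecial outside $v_a$ and the places of $S$ prime to $p$, and torsion-free at $v_a$.

For $Q=Q_m$ or $Q=\emptyset$, let $U_0(Q)$ be obtained by imposing Iwahori level at $Q$. Let $\Delta_Q$ be the $p$-part of $\prod_{v\in Q}(k_v^\times)^N$, where $k_v$ is the residue field, and let $U_1(Q)$ be the kernel of $U_0(Q)\to\Delta_Q$. Let $M_Q$ and $L_Q$ be the spaces of $\OO$-valued algebraic modular forms of levels $U_1(Q)$ and $U_0(Q)$, in the weight of $r_1$. We localize both at the maximal ideal defined by $\bar r$ in the unramified Hecke algebra. Then $M_Q$ is free over $\OO[\Delta_Q]$, with coinvariants $L_Q$ \cite[Lemma 3.3.1]{CHT}. We need three further properties.

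\emph{(i) The ring $R_{Q,0}$ acts on $M_Q$ through the Hecke algebra.} The base change of an eigenform is a sum of conjugate self-dual discrete representations, and it has an associated Galois representation \cite[Corollaire 5.3]{Lab}, \cite[Theorem 2.3]{Gue}. If the base change were not cuspidal, the two blocks of $\bar r$ would be isomorphic up to a power of $\omega$, contrary to (A1). So the Galois representation is automorphic in our sense. It is unramified at $v_a$, and by Lemma \ref{rigid} it gives a point of $R_Q$. Traces lie in the Hecke algebra by the Chebotarev density theorem, and (i) follows.

\emph{(ii) The spaces $L_Q$ and $M_\emptyset$ have the same eigensystems, and $\operatorname{rk}L_Q\le(N!)^q\operatorname{rk}M_\emptyset$.} At $v\in Q$, the Satake parameters of an eigenform in $L_Q$ are distinct modulo $\varpi$, while $|k_v|\equiv1$. The corresponding principal series is therefore irreducible, and the local component is unramified.

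\emph{(iii) There are generators $\delta_{i1},\dots,\delta_{iN}$ of the $i$-th factor of $\Delta_Q$ which act on $M_Q$ as roots of the characteristic polynomial of $\tau_i$.} This is local--global compatibility for subquotients of tame principal series.

For fixed $a$, \eqref{limit} identifies $R/\fm_R^a$ with the corresponding quotient of $R_{Q_m}$ for large $m$, as graded rings. The same follows for $R_0$ and $R_{Q_m,0}$, since a monomial of degree zero and length $a$ is a product of at least $a/2$ monomials of degree zero. The usual diagonal argument now gives a finite free module $M_\infty$ over $S_\infty=\OO[[\ZZ_p^{Nq}]]$, with a commuting action of $R_0$. Modulo any open ideal of $S_\infty$, it agrees with $M_{Q_m}$ for infinitely many $m$. Property (iii) holds for $M_\infty$.

Let $\cS\subset\Spec R$ be the inverse image of the support of $M_\infty$ in $\Spec R_0$. We regard $r_0$ and $r_1$ as points of $\Spec R$ through $\Pi\to\Gamma$.

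\begin{lem}\label{supp}
The point $r_1$ lies in $\cS$, and every irreducible component of $\cS$ through $r_1$ has dimension $2+Nq$. If $r_0\in\cS$, then $r_0$ is automorphic.
\end{lem}
\begin{proof}
The subring of $\mathrm{End}(M_\infty)$ generated by $R_0$ and $S_\infty$ is finite and torsion-free over $S_\infty$. By (iii) it is also finite over $R_0$. So $M_\infty$ is a finite $R_0$-module whose support has pure dimension $1+Nq$. Each $L_{Q_m}$ has a quotient $\OO$ on which the Hecke algebra acts through $r_1$. Hence $r_1\in\cS$.

The ring $R$ is the completion, at its homogeneous maximal ideal, of a finitely generated graded $R_0$-algebra $R'$. Choose $b$ of degree $1$ and $b'$ of degree $-1$ which do not vanish at $r_1$. Then $R'[1/bb']=R_0[1/bb'][b^{\pm1}]$. So a component through $r_1$ of the inverse image of the support in $\Spec R'$ is a graded domain of transcendence degree one over a component of the support. By the dimension formula it has dimension $2+Nq$ at the homogeneous maximal ideal. Its completion is equidimensional, by excellence. This gives the second assertion.

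If $r_0\in\cS$, then $M_\infty\otimes_{R_0,r_0}E\ne0$. Since $r_0(\tau_i)=1$, the $\delta_{ij}$ act unipotently on this space by (iii). So its coinvariants are non-zero. By (ii), $R_0$ acts on the coinvariants of $M_\infty$ through the Hecke algebra of $M_\emptyset$. Hence $r_0$ has the traces of an eigenform in $M_\emptyset$.
\end{proof}

\subsection{Points which lie on a single component}
Let $X\subset\Spec R$ be the closed subscheme on which $r|_{G_v}$ lies in $\cC_v$ for all $v\in S$. It is a scheme over the completed tensor product $A$ of the coordinate rings of the $\cC_v$. By \cite[Lemma 3.3]{BLGHT}, $A$ is a domain, and it remains one after any enlargement of $E$. With $g$ as in Lemma \ref{count}, we have
\[\dim A+g=2+Nq .\]
A \emph{special point} is a rigid lift of $\bar r$ on $\Pi$ over $\FF[[s]]$ with the following two properties. It is trivial on every $G_v$. It takes values in the order $\cA$ with $\fb=\fc=(s)$, and its reduction modulo $s\cA$ factors through $\Gamma$ and is full. Special points lie in $X$, above the closed point of $\Spec A$.

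\begin{lem}\label{unique}
Let $y$ be $r_1$ or a special point. Let $Y\subset X$ be an irreducible closed subset of dimension $2+Nq$ containing $y$. Then $Y$ contains every irreducible closed subset of $X$ through $y$.
\end{lem}
\begin{proof}
We show that $\widehat\OO_{X,y}$ is a quotient of a domain of dimension $1+Nq$. This suffices, because its quotient $\widehat\OO_{Y,y}$ has that dimension, and so $\OO_{X,y}=\OO_{Y,y}$.

In both cases $y$ takes values in an order $\cA$ over a discrete valuation ring. Its reduction is full, and is trivial on each $G_v$; for $r_1$ this uses \eqref{small}. The reduction of $Z(\cA)$ embeds in $Z(\bA)$. So by Lemma \ref{count}, the module $Z(\ad y)$ has rank at most $g$.

For $y=r_1$, the relative tangent space of $X/A$ therefore has dimension at most $g$. Also, $A$ is regular of dimension $\dim A-1$ at the image of $y$. The claim follows.

Let $y$ be special. The map $R\to\FF[[s]]$ is onto, since some matrix entry is a uniformizer. A lift of $s$ makes $X$ a scheme over $A[[s]]$. The continuous derivations at $y$ of the closed fibre of $X/A$ form the module $Z(\ad y)$, and one of them is $d/ds$. Hence $\widehat\OO_{X,y}$ is a quotient of $\widehat A[[x_1,\dots,x_{g-1}]]$, where $\widehat A$ is the completion of $A[[s]]$ at the prime generated by $\fm_A$. We have $\dim\widehat A=\dim A$, so it remains to show that $\widehat A$ is a domain. The normalization $B$ of $A$ is finite and local. Its residue field is $\FF$, by geometric irreducibility. The map $A\to\widehat A$ is regular, so $B\otimes_A\widehat A$ is a normal local ring. It is therefore a domain, and it contains $\widehat A$.
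\end{proof}

\subsection{Proof of Theorem \ref{purity}}
Let $Y$ be a component of $\cS$ through $r_1$. It has dimension $2+Nq$. It lies in $X$, since $\cC_v$ is the only component through $r_1|_{G_v}$. By a \emph{family} we mean a map $\Spec D\to X$ with $D$ a domain. By Lemma \ref{unique}, a family lies in $Y$ as soon as it passes through $r_1$, or through a special point of $Y$. We show in three steps that $r_0\in Y$.

\emph{Step 1: from $r_1$ to a special point.} Take
\[D=\OO[[s,t]]/(st-s_1^2),\qquad\fb=\fc=(s),\qquad I=(s-s_1,\,t-s_1).\]
Then $\cA/I\cA$ is the order over $\OO$ in which $r_1$ takes values. By \eqref{small}, the constant representation $r_1|_{G_v}$ takes values in $1+stM_N(D)\subset\cA^\times$. Apply Proposition \ref{lift} with these local lifts. We obtain a family through $r_1$. Its specialization at $\varpi=t=0$ is a special point $y_1$, and so $y_1\in Y$.

\emph{Step 2: from $r_0$ to a special point.} Take
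\[D=\OO[[u,s,t]]/(st-p^{e+1}u),\qquad\fb=\fc=(s),\qquad I=(u,\,s,\,t-p).\]
This ring is a domain, and $D/I=\OO$. The off-diagonal part of $\cA/I\cA$ consists of $s$ times the off-diagonal matrices over $\OO$, and it has square zero. So
\[r=\bigl(1+s(\beta+\gamma)\bigr)r_0\]
is a rigid lift with values in $\cA/I\cA$. Its reduction is full, because $\beta$ and $\gamma$ are non-zero modulo $\varpi$.

By \eqref{small}, the off-diagonal part of $r_v(p^eu)$ has the form
\[p^{e+1}u\,P(u)=s\,t\,P(u),\]
where $P$ has entries in $\OO[[u]]$ and $pP(0)=(\beta+\gamma)r_0$. Thus $r_v(p^eu)$ takes values in $\cA^\times$. As $t\equiv p$ modulo $I$, it lifts $r|_{G_v}$. Proposition \ref{lift} gives a family whose specialization at $I$ is $r_0$. Its specialization at $\varpi=u=t=0$ is a special point $y_0$. So $r_0\in Y$ if $y_0\in Y$.

\emph{Step 3: joining the special points.} For $i=0,1$, the reduction of $y_i$ modulo $s\cA$ is given by non-zero cocycles $\beta_i,\gamma_i$ of $\Gamma$, with values in $W(\bar\Sigma)$ and its dual. They vanish on $\Theta$ and on every $G_v$. Let $B$ be the span of $\beta_0,\beta_1$, and let $C$ be the span of $\gamma_0,\gamma_1$. Let $D$ be the completed local ring of the affine space $B\times C$ at the origin. Let $\fb$ and $\fc$ be generated by the linear forms on $B$ and on $C$.

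The tautological cocycles define a full homomorphism to $\bA^\times\rtimes\langle\jmath\rangle$. Apply Proposition \ref{lift} with $I=\fm$ and with trivial local lifts. Restricting the resulting family to the lines $s\mapsto(s\beta_i,s\gamma_i)$ gives two special points $y_0',y_1'$ which lie in one family.

The points $y_i$ and $y_i'$ agree modulo $s\cA$. Since
\[\FF[[s,t]]/(t(t-s))=\FF[[s]]\times_\FF\FF[[s]],\]
they glue to a rigid lift modulo $I\cA$, for $D=\FF[[s,t]]$, $\fb=\fc=(s)$ and $I=(t(t-s))$. Proposition \ref{lift}, again with trivial local lifts, puts $y_i$ and $y_i'$ in one family.

Hence $y_1,y_1',y_0',y_0$ and $r_0$ lie in $Y$, in this order. By Lemma \ref{supp}, $r_0$ is automorphic, and so it is pure of weight zero. Purity descends to the original field.\qed

\section{Vanishing of Asai Selmer groups}\label{vanishing}
Throughout this section, $\rho,\chi$ and $W$ satisfy the hypotheses of Theorem \ref{thmB}.

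\subsection{An automorphic lift}
Let $B$ be a large multiple of $p-1$.

\begin{prop}\label{seed}
There are a CM extension $K/F$ with $\zeta_p\notin K$, a de Rham twist $\rho_1$ of $\rho|_{G_K}$, and an automorphic $\sigma:G_K\to\GL_4(\OO)$ with the following properties.
\begin{enumerate}
\item We have $W(\rho_1)=W|_{G_{K^+}}$ and $\det\bar\rho_1=1$, and $\rho_1$ satisfies \textup{(BI)}. The Hodge--Tate weights of $\rho_1$ do not depend on $B$.
\item We have $\bar\sigma\cong\bar\rho_1^{\,\sharp}$. At each $v\nmid p$, the monodromy operators of $\sigma$ and $\rho_1^\sharp$ have the same Jordan type.
\item The places above $p$ split in $K/K^+$. At these places $\sigma$ is potentially diagonalizable, with Hodge--Tate weights $\pm\{0,B,2B,4B\}$.
\item The representation $\sigma$ is irreducible over every admissible extension.
\end{enumerate}
\end{prop}
\begin{proof}
Hypothesis (BI) survives twists and solvable extensions, because $\SL_2(\FF_p)$ is perfect. After an admissible extension, the places above $p$ split in $F$. Choose a de Rham character $\psi$ with $\psi\psi^c=\chi|_{G_F}$. Then $\psi\circ\mathrm{Ver}$ is the even extension $\chi\eta$ of $\chi|_{G_F}$. So $\rho_1=\rho\otimes\psi$ satisfies $W(\rho_1)=W$ and $\det\rho_1\circ\mathrm{Ver}=\nu$.

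The character $\bar\nu$ is totally even. Replace $F^+$ by the field which it cuts out. Hypothesis (2) of Theorem \ref{thmB} gives $F\not\subset F^+(\zeta_p)$. This also forces $\zeta_p\notin F$, since $F^+$ is real and $[F:F^+]=2$.

Now $\det\bar\rho_1$ extends to a class in $H^1(F^+,\overline\FF_p^\times)$, where $c$ acts on the coefficients by inversion. The obstruction to this class being a square lies in $\mathrm{Br}(F^+)[2]$. It is trivial at the real places, where this $H^1$ vanishes. So an admissible extension kills it, and then $\det\bar\rho_1=\mu^2$ with $\mu\mu^c=1$. Twisting by the Teichm\"uller lift of $\mu^{-1}$ does not change $W(\rho_1)$. This gives (1).

We now have $\bar\rho_1^{c\vee}\cong\bar\rho_1^c$. Hence $\bar\rho_1^{\,\sharp}$ is the restriction of $\bar\sigma=\Ind_F^{F^+}\bar\rho_1$. The determinant pairings on the two blocks make $\bar\sigma$ symplectic, with the totally odd multiplier $\bar\eta$. Choose a quadratic CM extension $K_0/F^+$ which is linearly disjoint from $F(\bar\sigma,\zeta_p)$. Then $\bar\sigma$ is absolutely irreducible on $G_{K_0(\zeta_p)}$. The subgroup generated by the elements of $p$-power order acts with constituents of dimension $2$.

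After an admissible extension, we may assume the following. Both $F$ and $K_0$ are unramified over $F^+$ at all finite places. The set $S_0$ of places above $p$ or below the ramification of $\rho_1$ splits in both fields. At the places of $S_0$ the representation $\bar\sigma$ is trivial, and $|k_v|\equiv1\bmod p$ if $v\nmid p$.

For each $v\in S_0$ we choose a lift of the trivial representation at one place of $K_0$ above $v$. For $v\mid p$, take $1\oplus\varepsilon^{-B}\oplus\varepsilon^{-2B}\oplus\varepsilon^{-4B}$. For $v\nmid p$, the representation $\rho_1^\sharp$ has the same Jordan type at the two places of $F$ above $v$. Take a generic lift of this type, namely a sum of characters and two-dimensional Steinberg parameters with sufficiently general unramified twists.

We now use two theorems of \cite{BLGGT}. Both concern a totally odd polarized residual representation over a CM field $K_0\not\ni\zeta_p$ which is irreducible over $K_0(\zeta_p)$. Both require $p\ge2(d_0+1)$, where $d_0$ is the largest dimension of a constituent of the subgroup generated by the elements of $p$-power order. Here $d_0=2$.
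\begin{itemize}
\item Theorem 4.3.1 gives a polarized lift $\sigma$ over $K_0$, with multiplier $\eta$ and unramified outside $S_0$, which is $\sim$ the chosen local lifts. It requires those above $p$ to be potentially diagonalizable with distinct weights.
\item Theorem 4.5.1 shows that such a $\sigma$ is automorphic over a CM extension $K_1/K_0$, which we may take linearly disjoint from $FK_0(\bar\sigma,\zeta_p)$.
\end{itemize}
In particular $\sigma$ is pure and generic, so it has the chosen Jordan types. Put $K=FK_1$. The multiplier is trivial on $G_K$, so $\sigma|_{G_K}$ is polarized in our sense.

Suppose that $\sigma$ becomes reducible over $K$ or over an admissible extension. In view of its reduction, it then has the form $\Sigma^\sharp$. By Lemma \ref{det}, its Hodge--Tate weights split into two pairs with equal sums, which is false. This proves (4), and $\sigma|_{G_K}$ is automorphic by quadratic base change.
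\end{proof}

\subsection{Matching the components above $p$}
The representation $\rho_1^\sharp$ has distinct Hodge--Tate weights, because $0$ is not a weight of $W$. Take $B$ larger than all their differences. After an admissible extension, at each $v\mid p$ we have
\[\rho_1^\sharp\sim\bigoplus_{i=1}^4\chi_{v,i},\qquad\sigma\sim\bigoplus_{i=1}^4\chi_{v,i}',\]
with crystalline characters of trivial reduction. We choose these compatibly with duality at $v$ and $v^c$. Let $M/K$ be a biquadratic admissible extension in which the places above $p$ split completely.

Choose a prime $\ell\nmid p(p^2-1)$. Choose a place $u\nmid p$ of $K^+$ which splits completely in $M(\zeta_\ell)$ and at which $\bar\sigma$ is unramified. By the Grunwald--Wang theorem, there is a character $\mu$ of $G_M$ of order $\ell$ which ramifies at exactly one of the places above $u$. Put $\bar\tau=\Ind_M^K(\bar\mu/\bar\mu^c)$. The inertia groups above $u$ show that the image of $\bar\tau$ is the wreath product $T=\mu_\ell\wr(\ZZ/2)^2$. They also show that $K(\bar\tau)$ and $K(\bar\sigma,\zeta_p)$ are linearly disjoint over $K$.

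By Section \ref{setup}, there are de Rham characters $\theta_0,\theta_1$ of $G_M$ with $\theta_i\theta_i^c=1$ and with the following weights. At the four places above $v$, the character $\theta_0$ has the weights of the $\chi'_{v,i}$, and $\theta_1$ has those of the $\chi_{v,i}$. Multiplying by Teichm\"uller lifts, we arrange that both reduce to $\bar\mu/\bar\mu^c$. The representations $\tau_i=\Ind_M^K\theta_i$ are polarized by diagonal pairings, since $M$ is CM. Put
\[\Sigma=\rho_1\otimes\tau_0,\qquad r_0=\Sigma^\sharp\cong\rho_1^\sharp\otimes\tau_0,\qquad r_1=\sigma\otimes\tau_1=\Ind_M^K(\sigma\otimes\theta_1).\]

The Hodge--Tate weights of $r_1$ are distinct, by the choice of $B$. So the four conjugates of the irreducible representation $\sigma|_{G_M}\otimes\theta_1$ are non-isomorphic. Hence $r_1$ is irreducible and automorphic. Over a finite extension of $K_v$, for $v\mid p$, we have
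\[r_0\sim\bigoplus_{i,j}\chi_{v,i}\chi'_{v,j}\sim r_1 .\]
Away from $p$ the $\tau_i$ are potentially unramified, so $r_0$ and $r_1$ have the same Jordan types.

\begin{lem}\label{check}
The common reduction $\bar r=\bar\sigma\otimes\bar\tau$ of $r_0$ and $r_1$ satisfies Assumption \ref{ass}.
\end{lem}
\begin{proof}
By (BI), Dickson's classification and Goursat's lemma, the commutator subgroup of $\bar\sigma(G_K)$ is $P=\SL_2(\FF')\times\SL_2(\FF')$, for a finite field $\FF'$. The group $H$ contains $P$ and $T$, and $P$ has index prime to $p$ in $\bar r(G_{K^+})$.

(A1). The group $P$ is perfect and contains $z$. As a $P$-module, $\fd$ is a sum of trivial modules and of trace zero adjoints of the two factors. So $H^1(H,\fd)=0$ by \cite[Lemma 2.48]{DDT}.

Let $a,b\in\SL_2(\FF_p)$ have traces outside $\{0,\pm2\}$, with $\tr a\neq\pm\tr b$. Let $t\in T$ have distinct eigenvalues. The ratios of distinct eigenvalues of $(a,b)$ lie in $\mu_{p^2-1}\smallsetminus\{\pm1\}$, and those of $t$ lie in $\mu_{2\ell}$. So $(a,b)\otimes t$ is regular. As $p\ge7$, every allowed $a$ has an allowed partner $b$, and then $-b$ is allowed too. The allowed $a$ span $M_2$, since they are non-scalar, have non-zero trace, and form a set stable under conjugation. So the pairs span $M_2\times M_2$. The elements $t$ span $M_4$: as $\ell\ge5$, we can vary any one non-zero entry and keep the eigenvalues distinct.

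(A2). The constituents of $\ad\bar\sigma$ are $1$, $\ad^0\bar\rho_1$, $\ad^0\bar\rho_1^c$ and $\bar\rho_1\otimes\bar\rho_1^c$. They are absolutely irreducible and pairwise non-isomorphic on $P$. A common constituent of $\ad\bar r$ and $\ad\bar r(1)$ would therefore give a common constituent of $\ad\bar\tau$ and $\ad\bar\tau(1)$. This is impossible, since there is $g\in G_K$ with $\bar\tau(g)=1$ and $\omega(g)\ne1$.

We may change $\bar\sigma(g)=(a,b)$ by any element of $P$ without changing $\bar\tau(g)$ or $\omega(g)$. Each of the two traces then takes at least $7$ values. The condition that no ratio of eigenvalues equals $\omega(g)$ excludes at most two values of $\tr a$, and then at most four values of $\tr b$. So it can be met.

(A3). Let $P_2$ be a Sylow $2$-subgroup of $\bar r(G_{K^+})$ containing $\jmath$. The subgroup $T$ is normal, and we take $\Theta=P_2T$. The group $P_2\cap P$ is a product of two generalized quaternion groups. So it contains $z$ and spans $M_2\times M_2$.
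\end{proof}

\begin{thm}\label{main}
We have $H^1_f(F^+,W)=0$.
\end{thm}
\begin{proof}
At each embedding, the four Hodge--Tate weights of $W$ are symmetric about $w/2>0$. So at least two weights of $W^\vee$ are negative. Each complex conjugation has a one-dimensional fixed space on $W^\vee$. Hence $H^1_f(K^+,W^\vee)\ne0$ by \eqref{euler}.

The symmetric pairing on $\tau_0$ gives a trivial summand of $\As(\tau_0)$. So $W$ is a direct summand of $W(\Sigma)=W\otimes\As(\tau_0)$. If $H^1_f(F^+,W)\ne0$, then Theorem \ref{purity} applies, and $r_0$ is pure of weight zero. By Lemma \ref{det}, the character $\det\Sigma\cdot\det\Sigma^c=\nu^4|_{G_K}$ then has finite order. This contradicts $w>0$.
\end{proof}

\section{Selmer groups of Bianchi modular forms}
\subsection{The Bloch--Kato conjecture}
\begin{thm}\label{bk}
Theorem \ref{thmA} holds.
\end{thm}
\begin{proof}
By (BI), there is a rational prime $\equiv1\bmod p$ which splits in $F$ and for which $\bar\rho_\Psi$ has distinct Frobenius eigenvalues at both places. So $\bar\rho_\Psi$ is irreducible and decomposed generic. By \cite[Theorem 4.3.1]{CN}, $\rho_\Psi$ is then crystalline above $p$ with weights $\{0,k+1\}$. As $k+1\le p-2$, it is potentially diagonalizable.

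We apply Theorem \ref{thmB} with the odd character $\chi=\theta\varepsilon^{j+1}$. We have $w=2(k-j)>0$. The Hodge--Tate weights of $W$ are
\[-j-1,\quad k-j,\quad k-j,\quad 2k+1-j,\]
and none of them is zero. Suppose that $\bar\eta=\bar\nu^a\omega^b$. Evaluating at $c$ shows that $b$ is odd. On inertia at $p$, the character $\bar\eta$ is trivial and $\bar\nu$ is an even power of $\omega$. This is a contradiction, since $\omega$ has even order there. Therefore $H^1_f(\QQ,W)=0$. The dimension of $H^1_f(\QQ,W^\vee(1))$ now follows from \eqref{euler}.

The Asai transfer of $\Psi$ is automorphic on $\GL_4/\QQ$ \cite{Ram}. Its twist by $\theta$ has archimedean factor $\Gamma_{\mathbb C}(s)\Gamma_{\mathbb R}(s-k-1+a)^2$, where $a\in\{0,1\}$ and $(-1)^a=(-1)^{k+1}\theta(-1)$. The functional equation sends $j+1$ to $2k+2-j\ge k+3$, which is in the region of absolute convergence. So the completed $L$-function is finite and non-zero at $j+1$. The factors $\Gamma_{\mathbb R}$ have no pole there, because $j-k+a$ is odd. The factor $\Gamma_{\mathbb C}$ has no pole if $j\ge0$, and a simple pole if $j\le-2$. This gives the order of vanishing.
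\end{proof}

\subsection{The cyclotomic tower}
Let $S$ be the set of primes dividing $p$, the discriminant, the level or the conductor of $\theta$. We form Iwasawa cohomology with $G_{\QQ,S}$.

A Frobenius eigenline in $\mathbb D_{\mathrm{crys}}(V)$ defines a saturated rank one submodule $\mathcal D^+$ of the $(\varphi,\Gamma)$-module $\mathcal D$ of $V\otimes\theta$. Write $\mathbf V,\mathbf D,\mathbf D^+$ for the cyclotomic deformations over the distribution algebra. The Selmer complex of \cite{Pot} is the fibre of
\[R\Gamma(G_{\QQ,S},\mathbf V)\longrightarrow R\Gamma(\QQ_p,\mathbf D/\mathbf D^+).\]
It is perfect over each affinoid, and its formation commutes with specialization \cite{Pot,KPX}. Imposing unramified conditions at the other primes of $S$ changes it only by torsion modules.

\begin{thm}\label{iw}
Theorem \ref{thmC} holds.
\end{thm}
\begin{proof}
For all but finitely many $\kappa$, the representation $V_\kappa=V\otimes\theta\kappa$ has trivial local $H^0$ and $H^2$ at every prime of $S$. We consider only such $\kappa$. By Poitou--Tate duality, the dual of $H^2(G_{\QQ,S},V_\kappa)$ then embeds in $H^1_f(\QQ,V_\kappa^\vee(1))$.

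On an even component, take $\kappa$ to be a large power of $\varepsilon$. The dual of $V$ is a twist of $V$, so $V_\kappa^\vee(1)$ is one of the representations $W$ of Theorem \ref{thmA}. On an odd component, with $k\ge1$, take $\kappa$ to be $\varepsilon$ times a character of finite order. Then $V_\kappa$ is a representation $W$ with $j=0$. In both cases $H^1_f(\QQ,V_\kappa^\vee(1))=0$, and so $H^2(G_{\QQ,S},V_\kappa)=0$. This group is the fibre of $H^2_{\mathrm{Iw}}$ at $\kappa$, which proves (1).

For (2), weak admissibility shows that the eigenline has Hodge--Tate weight less than $k+1$. So its weight is $0$. On an odd component, take $\kappa$ to be $\varepsilon$ times a character of finite order which is highly ramified at $p$. Then $\mathcal D_\kappa^+$ and $\mathcal D_\kappa/\mathcal D_\kappa^+$ have trivial $H^0$ and $H^2$. Since $\mathcal D_\kappa^+$ has weight $-1$, its one-dimensional $H^1$ is the image of the Bloch--Kato exponential. The local cohomology of $V_\kappa$ at the other primes of $S$ is zero. Hence $H^1$ of the specialized Selmer complex embeds in $H^1_f(\QQ,V_\kappa)=0$.

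The specialized complex has cohomology only in degrees $1$ and $2$. Its Euler characteristic is zero, since the $-1$ eigenspace of $c$ on $V_\kappa$ has dimension $3$ and $\mathcal D/\mathcal D^+$ has rank $3$. So it is acyclic. A perfect complex on a disc which is acyclic at one point has torsion cohomology.
\end{proof}

\subsection{Elliptic curves}
We end with cases of Jannsen's conjecture \cite{Jan}. For odd $m$, the representation below is a four-dimensional summand of $H^2(m)$ of the abelian surface $\mathrm{Res}_{F/F^+}\mathcal E$.

\begin{cor}\label{ell}
Let $\mathcal E$ be a non-CM elliptic curve over an imaginary CM field $F$, not geometrically isogenous to $\mathcal E^c$. Put $\rho=H^1(\mathcal E_{\overline F},\QQ_p)$. For all but finitely many $p$, and for all $m\ge4$, we have
\[H^2\bigl(G_{F^+,S},\As(\rho)(m)\otimes\eta^m\bigr)=0,\]
where $S$ is any finite set of places containing those above $p$ and the ramified ones.
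\end{cor}
\begin{proof}
Hypothesis (BI) holds for almost all $p$, by \cite[Th\'eor\`eme 6]{Ser} and Faltings' isogeny theorem. For a good prime $p\geq7$ unramified in $F$, the other hypotheses of Theorem \ref{thmB} hold for $\chi=\varepsilon^{3-m}\eta^m$, as in the proof of Theorem \ref{bk}. So $H^1_f(F^+,W)=0$ for $W=\As(\rho)\otimes\chi$. All local Frobenius weights and all Hodge--Tate weights of $W$ are positive, so $W$ has no local invariants at finite places. Poitou--Tate duality gives $H^2(G_{F^+,S},W^\vee(1))=0$, and $W^\vee(1)=\As(\rho)(m)\otimes\eta^m$.
\end{proof}

\end{document}
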